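\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{cor_group}{Corollary \ref{group}}
\newtheorem*{thm_ltwo}{Theorem \ref{ltwo}}
\newtheorem*{thm_round}{Theorem \ref{round}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\db}{\bar{\delta}}
\newcommand{\bt}{b^{(2)}}
\newcommand{\onto}{\twoheadrightarrow}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[Convexity of the Degrees]{Convexity of Degrees of Generalized Alexander Polynomials: Thurston Norms for Arbitrary Finitely Presented Groups}
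\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely presented group whose first $L^2$-Betti number vanishes. We prove that the function sending an epimorphism $\psi\colon G\onto\Z$ to the first $L^2$-Betti number of its kernel extends to a seminorm on $H^1(G;\R)$. Nothing else is assumed about $G$; in particular we do not assume the Atiyah conjecture. This answers, for all finitely presented groups, a question of Jaikin-Zapirain, Kudlinska and S\'anchez-Peralta.

More generally, the result holds in every homological degree and for every coefficient system $G\onto\Gamma$. When $\Gamma$ is poly-torsion-free-abelian, the function is Harvey's higher-order degree. The proof uses neither skew fields nor determinants, and works over any ring with a dimension function. We also show that, unlike the Thurston norm of a 3-manifold, these seminorms need not be polyhedral.
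\end{abstract}

\maketitle

Thurston \cite{Th} showed that the least complexity of a surface dual to a class $\psi\in H^1(X;\Z)$ of a compact orientable 3-manifold $X$ defines a seminorm with polyhedral unit ball. McMullen \cite{McM} bounded this seminorm from below by the degree of the Alexander polynomial. Cochran \cite{Co} and Harvey \cite{Ha1} obtained better bounds, the higher-order degrees $\db_\Gamma(\psi)$, from poly-torsion-free-abelian (PTFA) quotients $\Gamma$ of $\pi_1(X)$. In \cite{Ha2}, Harvey determined how $\db_\Gamma(\psi)$ varies with $\Gamma$. She applied this to a question of Taubes on symplectic structures and to a question of Simon on knot genus. These have since been answered by Friedl and Vidussi \cite{FV} and by S\'anchez-Peralta \cite{SP}, respectively.

The degrees depend only on the fundamental group, so they offer a way to define a Thurston norm for groups in general. To do so one has to allow arbitrary quotients $\Gamma$, and one has to understand how the degree varies with $\psi$. The first step is provided by $L^2$-Betti numbers. Let $X$ be a connected CW-complex, let $\pi_1(X)\onto\Gamma$ be any epimorphism, and let $X_\Gamma$ be the corresponding cover. For $\psi\colon\Gamma\onto\Z$ put
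\[
\delta^i_\Gamma(\psi)=\bt_i(X_\Gamma;\ker\psi).
\]
If $\Gamma$ is PTFA, then $\delta^1_\Gamma(\psi)$ is $\db_\Gamma(\psi)$ whenever it is finite. If $X$ is an aspherical 3-manifold with empty or toroidal boundary, other than the solid torus, and $\Gamma=\pi_1(X)$, then it is the Thurston norm of $\psi$ (see \cite{FL1}). In this paper we carry out the second step.

\begin{thm_ltwo}
Let $X$ be a connected CW-complex with finite $(i+1)$-skeleton and let $\pi_1(X)\onto\Gamma$ be an epimorphism. If $\bt_i(X_\Gamma;\Gamma)=0$, then $\delta^i_\Gamma$ is finite and extends to a seminorm on $H^1(\Gamma;\R)$. Otherwise $\delta^i_\Gamma(\psi)=\infty$ for all $\psi\neq0$.
\end{thm_ltwo}

\begin{cor_group}
Let $G$ be a finitely presented group with $\bt_1(G)=0$. There is a seminorm $\|\cdot\|_G$ on $H^1(G;\R)$ such that $\|\psi\|_G=\bt_1(\ker\psi)$ for every epimorphism $\psi\colon G\onto\Z$.
\end{cor_group}

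Several special cases were known. Friedl and Harvey \cite{FH} proved that the higher-order degrees of a 3-manifold are seminorms. Friedl and L\"uck \cite{FL2} attached a formal difference of polytopes to an $L^2$-acyclic complex whose group is torsion-free and satisfies the Atiyah conjecture. Funke and Kielak \cite{FK} treated free-by-cyclic groups, and Kielak \cite{Ki} showed that the Dieudonn\'e determinant of a matrix over a twisted Laurent ring has a single Newton polytope. The closest work is that of Jaikin-Zapirain, Kudlinska and S\'anchez-Peralta \cite{JKS}. They call $\psi\mapsto\bt_1(\ker\psi)$ the Thurston map, ask whether it is subadditive, and prove that it is for a large family of groups.

All earlier proofs known to us pass through a skew field and read off the degree from a Newton polytope. For $L^2$-Betti numbers such a skew field exists only under the Atiyah conjecture. Our second result shows that no argument producing a polytope can prove Theorem~\ref{ltwo}.

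\begin{thm_round}
There are a finitely presented group $G$, a metabelian quotient $\Gamma$ of $G$, and $x,y\in\Gamma$, such that $\delta^1_\Gamma$ is a seminorm and
\[
\delta^1_\Gamma(\psi)=\sum_{n=0}^\infty 2^{-n-2}\,|n\psi(x)+\psi(y)|
\]
on a plane in $H^1(\Gamma;\R)$ with coordinates $\psi(x),\psi(y)$. In particular, the unit ball of $\delta^1_\Gamma$ is not a polyhedron.
\end{thm_round}

We deduce Theorem~\ref{ltwo} from an algebraic statement, Theorem~\ref{main}, which holds for crossed products $R*\Z^k$ over any ring $R$ with a dimension function. There we view the degree as the growth rate of the homology carried by a long strip in $\Z^k$. It is thus a linear analogue of Milnor's directional entropy \cite{Mi2}. Directional entropy is not convex in general, and neither is the degree of a finitely generated module (Example~\ref{odometer}). We show that finite \emph{presentation} forces convexity. The homology carried by the hypotenuse of a lattice triangle of size $L$ can be pushed onto the two legs, up to an error of dimension $o(L)$. The triangle has about $L^2/2$ points and each contributes to the error, so the key point is a summability estimate, Lemma~\ref{summable}.

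In \S\ref{applications} we extend Corollary~\ref{group} to many finitely generated groups, treat groups of positive deficiency, and show that the unit ball is polyhedral whenever $L^2$-Betti numbers have bounded denominators. We also give a short negative answer, for groups of positive deficiency, to the question on the degrees $\delta_n$ at the end of \S2 of \cite{Ha2}. We do not know whether $\|\cdot\|_G$ itself can be non-polyhedral for a finitely presented group $G$.

\section{Definitions}\label{definitions}

All modules are left modules, and matrices act on row vectors from the right.

\begin{definition}
A \textbf{dimension function} on a ring $R$ assigns a number $\dim M\in[0,\infty]$ to each $R$-module $M$ so that
\begin{enumerate}
\item $\dim R=1$,
\item $\dim M=\dim M'+\dim M''$ whenever $0\to M'\to M\to M''\to0$ is exact,
\item $\dim M=\sup_\alpha\dim M_\alpha$ whenever $M$ is the directed union of submodules $M_\alpha$.
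\end{enumerate}
\end{definition}

We refer to (3) as continuity. One example is the rank over a skew field of any characteristic. Another is L\"uck's dimension over a von Neumann algebra with a faithful normal tracial state, such as the group von Neumann algebra $\N K$ of a group $K$ \cite[Theorem 6.7]{Lu}.

Let $A$ be a free abelian group of finite rank. A \textbf{crossed product} $S=R*A$ is a ring $\bigoplus_{p\in A}Ru_p$, where the $u_p$ are units, $u_0=1$, $u_pR=Ru_p$ and $Ru_pu_q=Ru_{p+q}$. We always assume that $R$ has a dimension function which is unchanged when a module is twisted by conjugation with $u_p$. Thus $\dim(u_pV/u_pV')=\dim(V/V')$ for $R$-submodules $V'\subset V$ of an $S$-module. For $\Omega\subset A$ we write
\[
V(\Omega)=\sum_{p\in\Omega}u_pV .
\]
An \textbf{order} on $A$ means a translation invariant total order. Given one, $V({\le}p)$ and $V({<}p)$ denote $V(\Omega)$ for $\Omega=\{q\le p\}$ and $\Omega=\{q<p\}$. We use similar notation for other sets defined by inequalities.

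The next two lemmas belong to the theory of mean length, or algebraic entropy (see \cite{SVV,LL}). We include the proofs.

\begin{lemma}\label{entropy}
Let $V$ be a finite dimensional $R$-submodule of an $S$-module. For every order and every F{\o}lner sequence $\Omega_n$ in $A$,
\[
\inf_{0<|\Omega|<\infty}\frac{\dim V(\Omega)}{|\Omega|}
=\lim_{n\to\infty}\frac{\dim V(\Omega_n)}{|\Omega_n|}
=\dim\frac{V({\le}0)}{V({<}0)} .
\]
\end{lemma}

\begin{proof}
Call the last number $\beta$. Add the points of a finite set $\Omega$ in increasing order. Each one raises the dimension by at least $\beta$, so $\dim V(\Omega)\ge\beta|\Omega|$. Given $\epsilon>0$, continuity gives a finite set $E$ of negative elements with $\dim V/(V\cap V(E))\le\beta+\epsilon$. All but $o(|\Omega_n|)$ points $p\in\Omega_n$ satisfy $p+E\subset\Omega_n$, and these raise the dimension by at most $\beta+\epsilon$. The others raise it by at most $\dim V$.
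\end{proof}

We denote the common value by $e_A(V)$. The \textbf{mean dimension} of an $S$-module $M$ is
\[
\dim_AM=\sup\{e_A(V)\mid V\subset M,\ \dim V<\infty\}.
\]
For a subgroup $A_0\subset A$, we write $\dim_{A_0}M$ for the mean dimension of $M$ over $R*A_0$.

\begin{lemma}\label{mean}
\begin{enumerate}
\item The supremum may be taken over finitely generated $V$. If such a $V$ generates $M$ over $S$, then $\dim_AM=e_A(V)$.
\item $\dim_A$ is a dimension function on $S$.
\item Suppose $A/A_0$ is free. Write $S=(R*A_0)*(A/A_0)$ and give $R*A_0$ the dimension function $\dim_{A_0}$. The resulting mean dimension is $\dim_A$.
\item If $A_0$ has finite index, then $\dim_{A_0}M=[A:A_0]\dim_AM$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $V'\subset V$ we have $e_A(V)\le e_A(V')+\dim(V/V')$, so the first claim follows from continuity. If $V$ generates $M$, each finitely generated $R$-submodule lies in some $V(E)$ with $E$ finite and nonempty, and $e_A(V(E))=e_A(V)$ by the F{\o}lner property.

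(2) Normalization and continuity follow from (1). Let $0\to M'\to M\to M''\to0$ be exact. Let $V'\subset M'$ and $V\subset M$ be finitely generated, and let $V''$ be the image of $V$ in $M''$. Then $\dim(V'+V)(\Omega)\ge\dim V'(\Omega)+\dim V''(\Omega)$, which gives $\dim_AM\ge\dim_AM'+\dim_AM''$.

For the reverse inequality, start with $V$ and $\epsilon>0$. Choose a finite set $E$ of negative elements with $\dim V''/(V''\cap V''(E))\le e_A(V'')+\epsilon$, and put $V'=M'\cap V(E\cup\{0\})$. Modulo $V(E)+V'$, the module $V$ has dimension at most $e_A(V'')+\epsilon$. Adding the points of $\Omega_n$ in increasing order, we get
\[
\dim V(\Omega_n)\le\dim V'(\Omega_n)+(e_A(V'')+\epsilon)|\Omega_n|+o(|\Omega_n|).
\]
Hence $e_A(V)\le e_A(V')+e_A(V'')+\epsilon$.

(3) The function $\dim_{A_0}$ is clearly invariant under the $u_p$. Each finitely generated $R*A_0$-submodule of $M$ is $W=V(A_0)$ for a finitely generated $V$. Order $A$ lexicographically, first by $A/A_0$ and then by $A_0$. The $R*A_0$-module $W({\le}0)/W({<}0)$ is generated by the image of $V$. By (1) and Lemma~\ref{entropy}, its mean dimension is $\dim V({\le}0)/V({<}0)$. So $e_{A/A_0}(W)=e_A(V)$.

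(4) Let $E\ni0$ be a set of coset representatives. If $\Omega_n$ is F{\o}lner in $A_0$, then $\Omega_n+E$ is F{\o}lner in $A$. So $e_{A_0}(V(E))=|E|\,e_A(V)$, and $V\subset V(E)$.
\end{proof}

For a nonzero homomorphism $\psi$ from a group to $\Z$, let $|\psi|$ be the index of its image.

\begin{definition}
The \textbf{degree} of an $S$-module $M$ in the direction of a nonzero $\psi\in\Hom(A,\Z)$ is
\[
\delta_M(\psi)=|\psi|\cdot\dim_{\ker\psi}M .
\]
We set $\delta_M(0)=0$.
\end{definition}

For example, if $S$ is a commutative Laurent polynomial ring over a field and $f\ne0$, then $\delta_{S/(f)}(\psi)$ is the width of the Newton polytope of $f$ in the direction $\psi$.

We now turn to spaces. Let $X$ be a connected CW-complex, let $\pi_1(X)\onto\Gamma$ be a coefficient system, and let $X_\Gamma$ be the corresponding cover. For a subgroup $K\subset\Gamma$ put
\[
\bt_i(X_\Gamma;K)=\dim_{\N K}H_i\bigl(\N K\otimes_{\Z K}C_*(X_\Gamma)\bigr).
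\]

\begin{definition}
The \textbf{$i^{th}$ $\Gamma$-degree} of a nonzero $\psi\in H^1(\Gamma;\Z)$ is
\[
\delta^i_\Gamma(\psi)=|\psi|\cdot\bt_i(X_\Gamma;\ker\psi).
\]
We set $\delta^i_\Gamma(0)=0$.
\end{definition}

For $i=1$ this depends only on $\pi_1(X)\onto\Gamma$. If moreover $\Gamma=\pi_1(X)$, it equals $|\psi|\,\bt_1(\ker\psi)$.

The two notions of degree are related as follows. Let $N$ be a normal subgroup of a group $K$, with $A=K/N$ free abelian of finite rank. Then $S=\N N\otimes_{\C N}\C K$ is a subring of $\N K$, and it is a crossed product $\N N*A$. Conjugation by $K$ preserves the trace of $\N N$, hence also its dimension function. The following is a relative form of the amenable approximation theorem of Dodziuk--Mathai \cite{DM} and Elek \cite{El}, and we use their argument.

\begin{proposition}\label{transfer}
For every chain complex $C$ of free $\Z K$-modules,
\[
\dim_AH_i(S\otimes_{\Z K}C)=\dim_{\N K}H_i(\N K\otimes_{\Z K}C).
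\]
\end{proposition}

\begin{proof}
Consider a complex of based free modules over any ring with a dimension function. Let $E$ and $E'$ run over the finite subsets of the bases in degrees $i$ and $i+1$. Let $\partial_E$ and $\partial_{E'}$ be the restrictions of $\partial$ to their spans, and let $\pi_E$ be the projection that kills $E$. Additivity and continuity give
\begin{equation}\label{supinf}
\dim H_i=\sup_E\,\inf_{E'}\bigl(\dim\ker\partial_E-\dim\ker\pi_E\partial_{E'}+\dim\ker\partial_{E'}\bigr).
\end{equation}
It therefore suffices to compare the kernels of a finite matrix $D$ over $\Z K$, with $m$ rows say.

Let $\mathcal K\subset\ell^2(K)^m$ be the kernel of $D$ and let $\kappa$ be its von Neumann dimension over $K$. For finite $\Omega\subset A$, let $\mathcal K_\Omega$ consist of the vectors in $\mathcal K$ supported on the cosets in $\Omega$. By \cite[Theorem 6.24]{Lu}, the dimension of the kernel of a finite matrix over a group ring is the same whether it acts on Hilbert modules or on free modules over the von Neumann algebra. So $\kappa$ is the dimension of the kernel of $D$ on $(\N K)^m$. The image of $D$ on $S^m$ is generated by the rows of $D$, so Lemmas~\ref{entropy} and \ref{mean} show that the kernel of $D$ on $S^m$ has mean dimension $\lim\dim_N\mathcal K_{\Omega_n}/|\Omega_n|$.

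Let $P$ and $P_\Omega$ be the orthogonal projections onto $\mathcal K$ and onto the vectors supported on $\Omega$. As $P$ is $K$-equivariant, $\tr_N(P_\Omega PP_\Omega)=\kappa|\Omega|$. The operator $P_\Omega PP_\Omega$ lies between the projections onto $\mathcal K_\Omega$ and onto $\overline{P_\Omega\mathcal K}$. Hence
\[
\dim_N\mathcal K_\Omega\le\kappa|\Omega|\le\dim_N\overline{P_\Omega\mathcal K}.
\]
Finally, $D$ maps $P_\Omega\mathcal K$ to vectors supported within a fixed distance of both $\Omega$ and its complement. So $\mathcal K_{\Omega_n}$ has codimension $o(|\Omega_n|)$ in $\overline{P_{\Omega_n}\mathcal K}$, and the limit is $\kappa$.
\end{proof}

\section{Main Results}\label{mainresults}

\begin{theorem}\label{main}
Let $S=R*A$ be a crossed product as in \S\ref{definitions}. Let $H$ be the homology at $C_i$ of a complex
\[
C_{i+1}\xrightarrow{\ \partial\ }C_i\xrightarrow{\ \partial\ }C_{i-1}
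\]
of free $S$-modules, where $C_{i+1}$ and $C_i$ are finitely generated. If $\dim_AH=0$, then $\delta_H$ is finite and extends to a seminorm on $\Hom(A,\R)$. Otherwise $\delta_H(\psi)=\infty$ for all $\psi\ne0$.
\end{theorem}

Taking $C_{i-1}=0$, we see that this applies to every finitely presented $S$-module. Before giving the proof, we deduce the statements about $L^2$-Betti numbers and discuss the finiteness hypothesis.

\begin{theorem}\label{ltwo}
Let $X$ be a connected CW-complex with finite $(i+1)$-skeleton and let $\pi_1(X)\onto\Gamma$ be an epimorphism. If $\bt_i(X_\Gamma;\Gamma)=0$, then $\delta^i_\Gamma$ is finite and extends to a seminorm on $H^1(\Gamma;\R)$. Otherwise $\delta^i_\Gamma(\psi)=\infty$ for all $\psi\neq0$.
\end{theorem}

\begin{proof}
Let $A=H_1(\Gamma;\Z)/\text{torsion}$, let $N$ be the kernel of $\Gamma\onto A$, and let $S=\N N*A$. Let $H$ be the $i^{th}$ homology of
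\[
S\otimes_{\Z\Gamma}C_*(X_\Gamma)=\N N\otimes_{\Z N}C_*(X_\Gamma).
\]
Proposition~\ref{transfer} with $K=\Gamma$ gives $\dim_AH=\bt_i(X_\Gamma;\Gamma)$. With $K=\ker\psi$ it gives $\delta_H(\psi)=\delta^i_\Gamma(\psi)$. Now apply Theorem~\ref{main}.
\end{proof}

Applying this to a presentation complex and its universal cover, we obtain the following.

\begin{corollary}\label{group}
Let $G$ be a finitely presented group with $\bt_1(G)=0$. There is a seminorm $\|\cdot\|_G$ on $H^1(G;\R)$ such that $\|\psi\|_G=\bt_1(\ker\psi)$ for every epimorphism $\psi\colon G\onto\Z$.
\end{corollary}

If $R$ is a skew field, then $S$ is Noetherian and there is no need to assume that $C_{i+1}$ is finitely generated. In general the assumption cannot be dropped. The next example is in the spirit of the example of Thouvenot and Weiss of a discontinuous directional entropy.

\begin{example}\label{odometer}
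Let $Y$ be the product of two copies of the 2-adic integers, with Haar measure. Let $A=\Z^2$ act by translation, and put $R=L^\infty(Y)$ and $S=R\rtimes A$. For $n\ge0$ let $\tau_n$ change the $n^{th}$ binary digit of the first coordinate if $n$ is even, and of the second if $n$ is odd. Then $\tau_n$ is piecewise a translation by $(\pm2^n,0)$ or $(0,\pm2^n)$, so it defines a unit $w_n\in S$. Let $M=S/\sum_nS(1-w_n)$ and let $V$ be the image of $R$ in $M$.

Over a small enough cylinder set, any finite collection of translates of the relations merely identifies certain generators $u_p$ with each other. Hence $\dim V(\Omega)$ is the expected number of orbits of $\langle\tau_0,\tau_1,\ldots\rangle$ that meet $\xi+\Omega$, for random $\xi\in Y$. Any $m$ of the $\tau_n$ with $n$ even divide each row $\xi+(\Z\times0)$ into classes of size $2^m$ and bounded diameter, and likewise for odd $n$ and columns. So $\delta_M$ vanishes on both coordinate functions $x$ and $y$. On the other hand, $x+y$ takes a value $\sum\pm2^n\neq0$ on the difference of two distinct points of an orbit. So $\delta_M(x+y)\ge1$.
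\end{example}

We now begin the proof of Theorem~\ref{main}. Fix bases of the $C_j$ and let $m$ be the rank of $C_i$. A chain can be written uniquely as $\sum_pu_pc_p$, where $c_p$ is a vector over $R$. Its \textbf{support} is the set of $p$ with $c_p\ne0$. Multiplication by $u_q$ translates supports by $q$. Since $C_{i+1}$ and $C_i$ are finitely generated, $\partial$ moves supports by a bounded distance.

Let $\cB\subset\cZ\subset C_i$ be the boundaries and the cycles. For $V\subset\cZ$ we write $\bar V$ for the image of $V$ in $H$. For $\Omega\subset A$ we write $H\langle\Omega\rangle$ for the $R$-submodule of $H$ represented by cycles supported in $\Omega$.

The first lemma settles finiteness. The argument goes back to Milnor \cite{Mi1}; see also \cite{JKS}.

\begin{lemma}\label{finite}
Let $\psi\ne0$. Then $\delta_H(\psi)<\infty$ if and only if $\dim_AH=0$.
\end{lemma}

\begin{proof}
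By Lemma~\ref{mean}(3) we may replace $R$ with $R*\ker\psi$, and so assume $A=\Z$. We must decide when $\dim H$ is finite. If $e_A(V)>0$ for some $V\subset H$, then $\dim H\ge\dim V([1,n])\ge n\,e_A(V)$ for all $n$.

Suppose $\dim_AH=0$, and let $V\subset\cZ$ be finitely generated over $R$. By Lemma~\ref{entropy}, each $\bar V({\le}n)/\bar V({<}n)$ has dimension zero. So $\bar V$ has dimension zero modulo $\bar V({\le}{-l})$ for every $l$. For large $l$ the latter lies in $H_-=H\langle(-\infty,0]\rangle$. Hence $\dim H/H_-=0$. Reversing the order, we get $\dim H/H_+=0$ for $H_+=H\langle[0,\infty)\rangle$. Thus $\dim H=\dim(H_-\cap H_+)$.

Let $z_\pm$ be cycles supported on these half-lines with $z_--z_+=\partial c$. Split $c=c_-+c_+$ in the same way. Then $z_--\partial c_-=z_++\partial c_+$ is supported in $[-r,r]$, where $r$ bounds the distance that $\partial$ moves supports. So $\dim H\le(2r+1)m$.
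\end{proof}

The second lemma bounds the homology carried by a strip.

\begin{lemma}\label{strip}
Let $M$ be a submodule of a finitely generated free $R*\Z$-module, and let $M_n$ consist of the elements of $M$ supported in $[0,n]$. For every $R*\Z$-homomorphism $\pi\colon M\to M''$,
\[
\limsup_{n\to\infty}\frac{\dim\pi(M_n)}{n}\le\dim_\Z M''.
\]
\end{lemma}

\begin{proof}
Let $a_l=\dim M_l/M_{l-1}$. By translation, $a_l$ is the dimension of the module of $0^{th}$ coefficients of elements of $M$ supported in $[-l,0]$. So the $a_l$ increase to a finite limit $a$, and $\dim M_n\le(n+1)a$.

Fix $l$ and put $V=M_l$. Looking at the coefficient in position $q+l$, we see that $V([0,q])/V([0,q-1])$ has dimension at least $a_l$. So the submodule $V([0,n-l])$ of $M_n$ has dimension at least $(n-l+1)a_l$. Therefore
\[
\dim\pi(M_n)\le\dim\pi(V)([0,n-l])+(n+1)a-(n-l+1)a_l .
\]
The upper limit in question is thus at most $e_\Z(\pi V)+a-a_l$. Let $l\to\infty$.
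\end{proof}

For the next two lemmas we assume that $A=\Z^2$ and $\dim_AH=0$. Let $x,y\colon A\to\Z$ be the coordinates and put $\psi=x+y$. Order $A$ lexicographically, first by $\psi$ and then by $x$. Fix a finitely generated $R$-submodule $V\subset\cZ$. Choose $r\ge1$ such that $V$ is supported in $[-r,r]^2$ and $\partial$ changes each coordinate of a support by at most $r$.

Let $\cB^n\subset\cB$ be the module of boundaries of chains supported in the half-plane $\{\psi\le n\}$. It is an $R*\ker\psi$-submodule, and $u_p\cB^n=\cB^{n+\psi(p)}$. Define
\[
\epsilon_j=\dim\frac{V({\le}0)+\cB^j}{V({<}0)+\cB^j}.
\]
Thus $\epsilon_j$ measures how much of $V$ cannot be moved into the past by a homology that rises at most $j$ levels.

\begin{lemma}\label{summable}
$\sum_{j\ge0}\epsilon_j\le(4r+1)m$.
\end{lemma}

\begin{proof}
The $R*\ker\psi$-module $(V(\psi\le0)+\cB^j)/(V(\psi<0)+\cB^j)$ is generated by the image of $V$. By Lemmas~\ref{entropy} and \ref{mean}(1), its mean dimension is $\epsilon_j$. Translating it down by $j$ levels and using additivity, we get
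\[
\sum_{j=0}^n\epsilon_j=\dim_{\ker\psi}P,\qquad\text{where}\quad P=\frac{V(\psi\le0)+\cB^0}{V(\psi<-n)+\cB^0}.
\]
The module $P$ maps onto $\bar P=\bar V(\psi\le0)/\bar V(\psi<-n)$. The same computation with $\cB$ in place of $\cB^j$ gives $\dim_{\ker\psi}\bar P=(n+1)e_A(\bar V)=0$.

Each element of the kernel of $P\to\bar P$ is represented by a boundary $b=\partial c$ that lies in $V(\psi\le0)+\cB^0$. Such a $b$ is supported in $\{\psi\le2r\}$. Write $c=c_-+c_+$, with $c_-$ supported in $\{\psi\le0\}$ and $c_+$ in $\{\psi>0\}$. Then $b-\partial c_-=\partial c_+$ represents the same element of $P$, and it is supported in $\{|\psi|\le2r\}$. Hence the kernel is a subquotient of the module of $i$-chains supported in $\{|\psi|\le2r\}$. That module is free of rank $(4r+1)m$ over $R*\ker\psi$.
\end{proof}

\begin{lemma}\label{triangle}
$e_{\ker\psi}(\bar V)\le\delta_H(x)+\delta_H(y)$.
\end{lemma}

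\begin{proof}
Let $Q=\{x\ge0,\ y\ge0\}$. For positive integers $L$ and $\rho$ put
\[
n=L+\rho,\qquad\Delta=Q\cap\{\psi\le L\},\qquad O=\{\psi\le L\}\setminus Q .
\]
The hypotenuse of $\Delta$ consists of $L+1$ points in a coset of $\ker\psi$. So by Lemma~\ref{entropy},
\begin{equation}\label{lower}
(L+1)\,e_{\ker\psi}(\bar V)\le\dim\bar V(\Delta).
\end{equation}

We first push most of $V(\Delta)$ out of the quadrant. Start with $V(O)+\cB^n$ and add the modules $u_pV$, for $p\in\Delta$, in increasing order. Every $q<p$ either lies in $O$ or is an earlier point of $\Delta$. So the step at $p$ adds dimension at most
\[
\dim\frac{V({\le}p)+\cB^n}{V({<}p)+\cB^n}=\epsilon_{n-\psi(p)} .
\]
Each level of $\psi$ contains at most $L+1$ points of $\Delta$. Hence $U=V(\Delta)\cap(V(O)+\cB^n)$ satisfies
\begin{equation}\label{error}
\dim V(\Delta)/U\le(L+1)\sum_{j\ge\rho}\epsilon_j .
\end{equation}

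Next we cut along the legs. Let $z\in U$ and write $z=z'+\partial c$, where $z'\in V(O)$ and $c$ is supported in $\{\psi\le n\}$. Split $c=c_Q+c'$, with $c_Q$ supported in $Q$ and $c'$ outside $Q$. The cycle
\[
w=z-\partial c_Q=z'+\partial c'
\]
is homologous to $z$. The first expression shows that $w$ is supported in $[-r,n+r]^2$. The second shows that $x<r$ or $y<r$ at every point of its support. So $w$ is supported in $W_x\cup W_y$, where
\[
W_x=[-r,r]\times[-r,n+r],\qquad W_y=[-r,n+r]\times[-r,r].
\]
Thus $\bar U\subset H\langle W_x\cup W_y\rangle$.

Among the cycles supported in $W_x\cup W_y$, those that vanish on $[-3r,3r]^2$ have codimension at most $(6r+1)^2m$. Such a cycle is the sum of a chain in $W_x$ and a chain in $W_y$ whose supports are more than $2r$ apart in the maximum norm. The boundaries of these two chains have disjoint supports, so both chains are cycles. It follows that
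\begin{equation}\label{legs}
\dim\bar U\le\dim H\langle W_x\rangle+\dim H\langle W_y\rangle+(6r+1)^2m .
\end{equation}

The cycles supported in $[-r,r]\times\Z$ form a submodule of a finitely generated free $R*\ker x$-module. Applying Lemma~\ref{strip} to the map from this submodule to $H$, we get
\[
\limsup_{L\to\infty}\frac{\dim H\langle W_x\rangle}{L}\le\dim_{\ker x}H=\delta_H(x).
\]
The same holds with $y$ in place of $x$. Now combine \eqref{lower}, \eqref{error} and \eqref{legs}, divide by $L$, and let $L\to\infty$ with $\rho$ fixed. This gives
\[
e_{\ker\psi}(\bar V)\le\sum_{j\ge\rho}\epsilon_j+\delta_H(x)+\delta_H(y).
\]
By Lemma~\ref{summable}, the sum tends to zero as $\rho\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{finite} we may assume that $\dim_AH=0$ and that $\delta_H$ is finite. By definition $\delta_H(n\psi)=|n|\,\delta_H(\psi)$. A finite, homogeneous, subadditive function on a lattice extends uniquely to a seminorm. So it remains to prove that
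\begin{equation}\label{subadd}
\delta_H(\psi_1+\psi_2)\le\delta_H(\psi_1)+\delta_H(\psi_2).
\end{equation}
If $\psi_1$ and $\psi_2$ are linearly dependent, this follows from homogeneity.

Otherwise let $A_0=\ker\psi_1\cap\ker\psi_2$. By Lemma~\ref{mean}(3), we may replace $R$ by $R*A_0$ and $A$ by $A/A_0$ without changing the three degrees or $\dim_AH$. Now $(\psi_1,\psi_2)$ embeds $A$ in $\Z^2$ with finite index. Choose $n\ge1$ so that the image contains $n\Z^2$, and let $A'\subset A$ be the preimage of $n\Z^2$.

The complex satisfies the hypotheses of the theorem over $R*A'$ as well. For $\psi\ne0$ we have
\[
[A:A']=[\psi(A):\psi(A')]\cdot[\ker\psi:\ker\psi\cap A'].
\]
So by Lemma~\ref{mean}(4), passing to $A'$ multiplies every degree by $[A:A']$, and $\dim_{A'}H=0$. On $A'$, the classes $\psi_1/n$ and $\psi_2/n$ are the coordinates of an isomorphism with $\Z^2$.

We may therefore assume that $A=\Z^2$, $\psi_1=x$ and $\psi_2=y$. Every finitely generated $R$-submodule of $H$ is $\bar V$ for some finitely generated $V\subset\cZ$. Taking the supremum over $V$ in Lemma~\ref{triangle} gives \eqref{subadd}.
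\end{proof}

\section{Applications}\label{applications}

\subsection{The Thurston norm of a group}

The zero set of a seminorm is a subspace. So Theorem~\ref{ltwo} has the following consequence, in which we need not assume anything about $\bt_1(G)$.

\begin{corollary}
Let $G$ be a finitely presented group and let $\psi_1,\dots,\psi_k$ be nonzero classes in $H^1(G;\Z)$ with $\bt_1(\ker\psi_j)=0$. Then $\bt_1(\ker\psi)=0$ for every nonzero integral class $\psi$ in their span.
\end{corollary}

We say that a group $\Gamma$ has \textbf{bounded denominators} if there is a $d\geq1$ such that the kernel of every finite matrix over $\Z\Gamma$ has $\N\Gamma$-dimension in $\frac1d\Z$. This is a weak form of the Atiyah conjecture.

\begin{proposition}
The conclusion of Corollary~\ref{group} holds for every finitely generated group $G$ with $\bt_1(G)=0$ that is of type $FP_2$ over $\mathbb Q$ or has bounded denominators.
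\end{proposition}

\begin{proof}
Take a presentation of $G$ with finitely many generators. Let $X_n$ be the complex of the first $n$ relators, with the coefficient system $\pi_1(X_n)\onto G$. For every subgroup $K\subset G$, the modules $H_1(\N K\otimes_{\Z K}C_*((X_n)_G))$ form a sequence of surjections with direct limit $H_1(K;\N K)$. Once their dimensions are finite, these dimensions decrease to $\bt_1(K)$ by continuity.

For $K=G$ the dimensions are finite and tend to zero. Under either hypothesis they are eventually constant, hence eventually zero. By Theorem~\ref{ltwo}, the degree $\delta^1_G$ of $X_n$ is a seminorm for large $n$. These seminorms decrease to $|\psi|\,\bt_1(\ker\psi)$ on nonzero integral classes, and a limit of seminorms is a seminorm.
\end{proof}

For a finite complex $X$ with $L^2$-acyclic universal cover, Friedl and L\"uck \cite{FL1} study the twisted $L^2$-Euler characteristic $\chi^{(2)}(X;\psi)=\sum_i(-1)^i\delta^i_{\pi_1(X)}(\psi)$. By Theorem~\ref{ltwo}, it is always a difference of two seminorms. For the groups considered in \cite{Ha2} one seminorm suffices.

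\begin{corollary}
Let $X$ be the complex of a finite presentation of $G$ with positive deficiency. If $\bt_1(G)=0$ and $\beta_1(G)\ge2$, then $-\chi^{(2)}(X;\psi)=\|\psi\|_G$.
\end{corollary}

\begin{proof}
Since $G$ is infinite and $\bt_1(G)=0$, we have $\bt_2(X_G;G)=\chi(X)\le0$. So the kernel of $\partial_2$ over $\N G$ has dimension zero. It is a submodule of a free module, hence it vanishes. For $K=\ker\psi$, the module $\N K\otimes_{\Z K}\Z G$ embeds in $\N G$, so $\partial_2$ is injective over $\N K$ too. Thus $\delta^2_G(\psi)=0$. Also $\delta^0_G(\psi)=0$, because $K$ is infinite.
\end{proof}

\subsection{The shape of the unit ball}

Under a weak form of the Atiyah conjecture we recover polyhedrality, whether or not the group has torsion.

\begin{proposition}
In Theorem~\ref{ltwo}, suppose that $\bt_i(X_\Gamma;\Gamma)=0$ and that $\Gamma$ has bounded denominators. Then $\delta^i_\Gamma$ is the maximum of finitely many rational linear forms.
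\end{proposition}

\begin{proof}
The dimension of the kernel of a matrix over $\Z[\ker\psi]$ is unchanged by induction to $\Gamma$ \cite[Theorem 6.29]{Lu}. So by \eqref{supinf}, the seminorm $d\cdot\delta^i_\Gamma$ takes integer values on $H^1(\Gamma;\Z)$. A seminorm with integer values on a lattice is the maximum of finitely many integral linear forms \cite{Th,dlS}.
\end{proof}

Without this hypothesis the conclusion fails. The example below uses the known device of splitting an operator on the lamplighter group into finite blocks (see \cite{DS,Gr}).

\begin{theorem}\label{round}
There are a finitely presented group $G$, a metabelian quotient $\Gamma$ of $G$, and $x,y\in\Gamma$, such that $\delta^1_\Gamma$ is a seminorm and
\[
\delta^1_\Gamma(\psi)=\sum_{n=0}^\infty 2^{-n-2}\,|n\psi(x)+\psi(y)|
\]
on a plane in $H^1(\Gamma;\R)$ with coordinates $\psi(x),\psi(y)$. In particular, the unit ball of $\delta^1_\Gamma$ is not a polyhedron.
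\end{theorem}

\begin{proof}
Let $\sigma$ and $s$ be the standard generators of $\Z/2\wr\Z$, with $\sigma^2=1$. By Baumslag's theorem \cite{Ba}, this group embeds in a finitely presented metabelian group $\Lambda$. Let $A$ be free abelian on $x$ and $y$, and put $\Gamma=\Lambda\times A$, $R=\N\Lambda$ and $S=R[A]$. The plane in the statement is $\Hom(A,\R)$.

The elements $e_j=s^{-j}\frac{1+\sigma}{2}s^j$ are commuting independent projections of trace $\frac12$. Put
\[
U=\begin{pmatrix}x\,e_0s&1-e_0\\ y(1-e_1)&e_1s^{-1}\end{pmatrix},\qquad M=S^2/S^2(I-U).
\]
We first compute $\delta_M$. For $a,b\ge0$ let
\[
q_{a,b}=(1-e_{a+1})(1-e_{-b})\prod_{-b<j\le a}e_j .
\]
These are orthogonal projections of trace $2^{-a-b-2}$, and their traces add up to $1$. Note that $s^{-1}q_{a,b}s=q_{a+1,b-1}$ for $b\ge1$. Let $F_{a,b}$ and $F'_{a,b}$ be the copies of $Sq_{a,b}$ in the two summands of $S^2$. Right multiplication by $U$ gives the isomorphisms
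\[
F_{a,b}\xrightarrow{xs}F_{a+1,b-1}\ \ (b\ge1),\qquad F_{a,0}\xrightarrow{1}F'_{a,0},
\]
\[
F'_{a,b}\xrightarrow{s^{-1}}F'_{a-1,b+1}\ \ (a\ge1),\qquad F'_{0,b}\xrightarrow{y}F_{0,b}.
\]
So $U$ cyclically permutes the $2n+2$ modules with $a+b=n$, and one trip around the cycle is multiplication by $x^ny$. The cokernel of $I-U$ on their sum is therefore
\[
M_n=Rq_{0,n}\otimes_\C\C[A/\langle x^ny\rangle].
\]
The quotient of $S^2$ by the sum of all the $F_{a,b}$ and $F'_{a,b}$ has $R$-dimension zero. By the snake lemma, so do the kernel and cokernel of $\bigoplus_nM_n\to M$. Hence $\delta_M=\sum_n\delta_{M_n}$.

Let $\psi\colon A\onto\Z$. If $\psi(x^ny)\ne0$, then $\ker\psi$ acts freely on $A/\langle x^ny\rangle$ with $|\psi(x^ny)|$ orbits. If $\psi(x^ny)=0$, it acts trivially. In both cases $\delta_{M_n}(\psi)=2^{-n-2}|\psi(x^ny)|$. So $\delta_M$ is the function in the statement.

It remains to realize $M$. The matrix $D=2(I-U)$ has entries $D_{jk}=\sum_\gamma D_{jk}^\gamma\,\gamma$ in $\Z\Gamma$. Let $G$ be the quotient of the free product of $\Gamma$ and the free group on $g_1,g_2$ by the two relators
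\[
\prod_{k,\gamma}\gamma\,g_k^{D_{jk}^\gamma}\,\gamma^{-1}\qquad(j=1,2),
\]
with the factors in any order. Map $G$ onto $\Gamma$ by killing $g_1$ and $g_2$. Let $Y$ be a finite presentation complex of $\Gamma$, and let $X$ be the resulting presentation complex of $G$. Then $C_*(X_\Gamma)$ is the direct sum of $C_*(Y_\Gamma)$ and the complex $D\colon\Z\Gamma^2\to\Z\Gamma^2$ in degrees $2$ and $1$.

The module $H_1(S\otimes_{\Z\Gamma}C_*(Y_\Gamma))$ has $R$-dimension $\bt_1(\Lambda)$. This is zero, as $\Lambda$ is infinite and amenable \cite[Theorem 7.2]{Lu}. By Proposition~\ref{transfer}, $\delta^1_\Gamma=\delta_M$ on $\Hom(A,\Z)$. These values are finite, so $\delta^1_\Gamma$ is a seminorm by Theorem~\ref{ltwo}. Its restriction to the plane has a corner along each of the lines $n\psi(x)+\psi(y)=0$.
\end{proof}

The same phenomenon occurs for universal covers in higher degrees. Wedge two 3-spheres onto $Y$ and attach two 4-cells according to $D$. This gives a finite complex with fundamental group $\Gamma$ for which $\delta^3_\Gamma$ restricts to the same non-polyhedral seminorm.

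\subsection{The degrees $\delta_n$ in positive rank}

When $\bt_1(X_\Gamma;\Gamma)>0$ our degrees are infinite, and Harvey uses the torsion submodule instead. Let $G_r^{(n)}$ be the rational derived series of $G$, let $\Gamma_n=G/G_r^{(n+1)}$, and let $\psi\colon G\onto\Z$. Let $\K_n$ be the skew field of fractions of the group ring of $\ker(\psi\colon\Gamma_n\to\Z)$. Then $\delta_n(\psi)$ is the $\K_n$-dimension of the torsion submodule of $H_1(G;\K_n[t^{\pm1}])$. She asks in \cite{Ha2} whether $\delta_n(\psi)$ is nondecreasing for $n\geq1$. Her theorem shows that it is for groups of positive deficiency when these modules are torsion. Without the torsion assumption it is not.

\begin{proposition}
For each $n\ge1$ there are a group $G$ with four generators and one relator, and a class $\psi\colon G\onto\Z$, such that $\delta_n(\psi)>0$ and $\delta_{n+1}(\psi)=0$.
\end{proposition}

\begin{proof}
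Let $P=\langle a,b\mid v\rangle$ be the trefoil group and let $F$ be free on $c,d$. Choose $w\in F^{(n+2)}\setminus F^{(n+3)}$, where $F^{(j)}$ is the derived series, and put $G=\langle a,b,c,d\mid vw\rangle$. Let $\psi$ be the abelianization on $a,b$ and zero on $c,d$. The groups $G$ and $P*F$ have the same quotient by the $(n+2)^{nd}$ derived subgroup. So they have the same $\Gamma_n$ and the same $\Gamma_{n+1}$.

The Fox derivatives of $w$ vanish in $\Z\Gamma_n$, because $F^{(n+1)}$ dies in $\Gamma_n$. So $H_1(G;\K_n[t^{\pm1}])$ equals $H_1(P*F;\K_n[t^{\pm1}])$, which contains $H_1(P;\K_n[t^{\pm1}])$. The latter is $H_1([P,P];\K_n)$. Since $[P,P]$ is free of rank two, it has dimension $1$ or $2$ over $\K_n$. Thus $\delta_n(\psi)>0$.

The rational derived series of $F$ is its derived series, so the retraction $P*F\to F$ shows that $F/F^{(n+2)}$ embeds in $\Gamma_{n+1}$. As $w\notin F^{(n+3)}$, the Magnus embedding shows that $\partial w/\partial c$ or $\partial w/\partial d$ is nonzero in $\Z[F/F^{(n+2)}]$. Since $\psi(F)=0$, this element is a unit of $\K_{n+1}$. So the cokernel of the Fox Jacobian of $vw$ is a free $\K_{n+1}[t^{\pm1}]$-module. It contains $H_1(G;\K_{n+1}[t^{\pm1}])$, and hence $\delta_{n+1}(\psi)=0$.
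\end{proof}

This does not settle the question for 3-manifold groups.

\begin{thebibliography}{McM}

\bibitem[Ba]{Ba} G. Baumslag, \emph{Subgroups of finitely presented metabelian groups}, J. Austral. Math. Soc. \textbf{16} (1973).

\bibitem[Co]{Co} T. Cochran, \emph{Noncommutative knot theory}, Algebr. Geom. Topol. \textbf{4} (2004).

\bibitem[dlS]{dlS} M. de la Salle, \emph{On norms taking integer values on the integer lattice}, C. R. Math. Acad. Sci. Paris \textbf{354} (2016).

\bibitem[DS]{DS} W. Dicks and T. Schick, \emph{The spectral measure of certain elements of the complex group ring of a wreath product}, Geom. Dedicata \textbf{93} (2002).

\bibitem[DM]{DM} J. Dodziuk and V. Mathai, \emph{Approximating $L^2$ invariants of amenable covering spaces: a combinatorial approach}, J. Funct. Anal. \textbf{154} (1998).

\bibitem[El]{El} G. Elek, \emph{The rank of finitely generated modules over group algebras}, Proc. Amer. Math. Soc. \textbf{131} (2003).

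\bibitem[FH]{FH} S. Friedl and S. Harvey, \emph{Non-commutative multivariable Reidemeister torsion and the Thurston norm}, Algebr. Geom. Topol. \textbf{7} (2007).

\bibitem[FL1]{FL1} S. Friedl and W. L\"uck, \emph{$L^2$-Euler characteristics and the Thurston norm}, Proc. London Math. Soc. \textbf{118} (2019).

\bibitem[FL2]{FL2} S. Friedl and W. L\"uck, \emph{Universal $L^2$-torsion, polytopes and applications to 3-manifolds}, Proc. London Math. Soc. \textbf{114} (2017).

\bibitem[FV]{FV} S. Friedl and S. Vidussi, \emph{Twisted Alexander polynomials detect fibered 3-manifolds}, Ann. of Math. \textbf{173} (2011).

\bibitem[FK]{FK} F. Funke and D. Kielak, \emph{Alexander and Thurston norms, and the Bieri--Neumann--Strebel invariants for free-by-cyclic groups}, Geom. Topol. \textbf{22} (2018).

\bibitem[Gr]{Gr} \L. Grabowski, \emph{On Turing dynamical systems and the Atiyah problem}, Invent. Math. \textbf{198} (2014).

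\bibitem[Ha1]{Ha1} S. Harvey, \emph{Higher-order polynomial invariants of 3-manifolds giving lower bounds for the Thurston norm}, Topology \textbf{44} (2005).

\bibitem[Ha2]{Ha2} S. Harvey, \emph{Monotonicity of degrees of generalized Alexander polynomials of groups and 3-manifolds}, Math. Proc. Cambridge Philos. Soc. \textbf{140} (2006).

\bibitem[JKS]{JKS} A. Jaikin-Zapirain, M. Kudlinska and P. S\'anchez-Peralta, \emph{Thurston norm, polytopes and splitting complexity}, arXiv:2606.31774.

\bibitem[Ki]{Ki} D. Kielak, \emph{The Bieri--Neumann--Strebel invariants via Newton polytopes}, Invent. Math. \textbf{219} (2020).

\bibitem[LL]{LL} H. Li and B. Liang, \emph{Sofic mean length}, Adv. Math. \textbf{353} (2019).

\bibitem[Lu]{Lu} W. L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.

\bibitem[McM]{McM} C. McMullen, \emph{The Alexander polynomial of a 3-manifold and the Thurston norm on cohomology}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002).

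\bibitem[Mi1]{Mi1} J. Milnor, \emph{Infinite cyclic coverings}, Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968.

\bibitem[Mi2]{Mi2} J. Milnor, \emph{On the entropy geometry of cellular automata}, Complex Systems \textbf{2} (1988).

\bibitem[SVV]{SVV} L. Salce, P. V\'amos and S. Virili, \emph{Length functions, multiplicities and algebraic entropy}, Forum Math. \textbf{25} (2013).

\bibitem[SP]{SP} P. S\'anchez-Peralta, \emph{Simon's knot genus problem and Lewin 3-manifold groups}, arXiv:2603.26580.

\bibitem[Th]{Th} W. Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. \textbf{59} (1986), no. 339.

\end{thebibliography}

\end{document}
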